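\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{conj}[defn]{Conjecture}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[defn]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
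\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Eff}{Eff}
\DeclareMathOperator{\Mov}{Mov}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PsAut}{PsAut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Conv}{Conv}
\DeclareMathOperator{\rk}{rk}

\title[The relative cone conjecture and large Picard number]{The relative movable cone conjecture for K-trivial fibrations with Calabi--Yau factors of large Picard number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the weak relative Kawamata--Morrison movable cone conjecture, and the finiteness of minimal models, for a class of terminal $K$-trivial fibrations whose fibres may involve all three types of Beauville--Bogomolov factors. Besides the abelian, symplectic and rational factors treated by Faucher, we allow any $\Q$-factorial terminal irreducible Calabi--Yau variety of dimension $n$ and Picard number greater than $n^{3n^4}$. In particular, the movable, nef and effective cone conjectures hold for these varieties. The proof uses no Torelli theorem. Its main step shows, by reduction modulo $p$, that a big divisor of large volume dominates a large multiple of a nonzero integral effective class.
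\end{abstract}

\maketitle

\section{Introduction}

The cone theorem describes the part of the Mori cone on which the canonical class is negative, so it says nothing about a $K$-trivial variety. The nef and movable cones of such a variety can be round or have infinitely many faces. Morrison \cite{Mor96}, Kawamata \cite{Kaw97} and Totaro \cite{Tot10} predicted that these cones are polyhedral up to symmetry. We recall the relative movable form of their prediction.

For a convex cone $C$, let $C^+$ be the convex hull of the rational points of $\overline C$. A subcone $\Pi$ is a \emph{weak fundamental domain} for a linear group $\Gamma$ if its translates cover the cone and each translate either equals $\Pi$ or misses its interior. It is a \emph{fundamental domain} if, in addition, its stabiliser is trivial.

\begin{conj}[The (weak) relative movable cone conjecture]\label{conj}
Let $f\colon (X,\Delta)\to S$ be a $\Q$-factorial klt $K$-trivial fibration. Then $\Mov^+(X/S)$ has a rational polyhedral (weak) fundamental domain for the image of $\PsAut(X/S,\Delta)$ in $\GL(N^1(X/S)_\R)$.
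\end{conj}

Over a point, the conjecture is known for surface pairs \cite{Tot10}, abelian varieties \cite{PS12}, hyperk\"ahler manifolds \cite{Mar11}, and $\Q$-factorial terminal primitive symplectic varieties with $b_2\ge5$ \cite{LMP24}. Gachet \cite{Gac25} proved it for finite quotients of products of abelian varieties, such symplectic varieties and rational surfaces. These results rest on a Torelli theorem or on another direct construction of automorphisms. No such construction is available for the remaining factors of the Beauville--Bogomolov decomposition, the irreducible Calabi--Yau varieties.

In the relative setting, the work of Kawamata \cite{Kaw97}, Li--Zhao \cite{LZ25}, Li \cite{Li23} and H\"oring--Pacienza--Xie \cite{HPX24} reduces the problem to the generic fibre, and Li--Zheng \cite{LZh26} construct fundamental domains for degenerate cones. The result closest to ours is Faucher's \cite[Theorem A]{Fau26}. It proves the weak conjecture for terminal fibrations whose very general fibre is a quotient of a product as in (i)--(iii) below. There the group must act freely in codimension one, and the symplectic factors must have $b_2\geq 5$ and terminating minimal model programs. Our main theorem adds Calabi--Yau factors and drops these conditions.

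\begin{thmx}\label{thmA}
Let $f\colon(X,\Delta)\to S$ be a $K$-trivial fibration with $(X,\Delta)$ $\Q$-factorial and terminal. Suppose that for very general $s\in S$ the boundary $\Delta|_{X_s}$ is a $\Q$-divisor and there is a finite surjective morphism
\[A\times\prod_iY_i\times\prod_jS_j\times\prod_kZ_k\longrightarrow X_s,\]
where
\begin{enumerate}[(i)]
\item $A$ is an abelian variety;
\item each $Y_i$ is a $\Q$-factorial terminal projective primitive symplectic variety with $\Mov^+(Y_i)\subset\Eff(Y_i)$;
\item each $S_j$ is a smooth rational surface underlying a klt Calabi--Yau pair;
\item each $Z_k$ is a $\Q$-factorial terminal irreducible Calabi--Yau variety with $\rho(Z_k)>n_k^{3n_k^4}$, where $n_k=\dim Z_k$.
\end{enumerate}
Then $(X,\Delta)$ satisfies the weak relative movable cone conjecture over $S$ and has finitely many minimal models over $S$ up to isomorphism. If $\Mov(X/S)$ is non-degenerate, then it satisfies the relative movable cone conjecture.
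\end{thmx}

Nothing is assumed about the automorphisms, the cones or the linear systems of the factors $Z_k$. The theorem already has content when $S$ is a point.

\begin{corx}\label{corB}
Let $Z$ be a $\Q$-factorial terminal irreducible Calabi--Yau variety of dimension $n$ with $\rho(Z)>n^{3n^4}$. Then every rational pseudoeffective class on $Z$ is effective, and $\Eff(Z)$ and $\Mov^+(Z)$ have rational polyhedral fundamental domains for $\PsAut(Z)$. Moreover, $Z$ has finitely many minimal models up to isomorphism, and each satisfies the nef cone conjecture.
\end{corx}

The main step is the following analogue of Minkowski's theorem on lattice points.

\begin{thmx}\label{thmC}
For every $n\ge3$ there is $c_n>0$ with the following property. Let $Z$ be as in Corollary \ref{corB} and let $D$ be a big $\Q$-divisor on $Z$. Then there is an integral Weil divisor $\Theta\not\equiv0$, numerically equivalent to an effective $\Q$-divisor, such that $D-c_n\vol(D)^{1/n}\,\Theta$ is pseudoeffective.
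\end{thmx}

To prove it we reduce to an ample divisor $L$ and compare its successive minima at a very general point. If they are far apart, they define a fibration, and $\Theta$ is its relative canonical class. If they are comparable, we pass to characteristic $p$. There the Frobenius pushforward of a line bundle serves as a line bundle with fractional class. A large Picard number provides many classes in $H^1(\Omega^1)$, and a counting argument shows that one of them dies away from a divisor of bounded size.

Theorem \ref{thmC} bounds the volume of the vertices of the convex hull of the integral big classes. The automorphisms then come from the finiteness theorems of Birkar \cite{Bir23} and Serebrennikov \cite{Ser26}, through a criterion of Looijenga \cite{Loo14}.

Several of the tools have a history. Szendr\H{o}i \cite{Sze99} obtained finiteness of orbits from boundedness on threefolds. Fibrations attached to gaps between local positivity invariants go back to Hwang--Keum \cite{HK03}, and successive minima are due to Ambro--Ito \cite{AI20}. Jets along the diagonal and Frobenius are used for polarisations of normalised volume in OpenAI's proof of nonvanishing; see the account by Hu--Ji--Liu \cite{HJL26}. Lemma \ref{lem:count} is a form of the Le Potier--Simpson estimate, compare \cite{Lan04}. Galois cohomology is used as in \cite{BLvL20}.

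We do not prove Conjecture \ref{conj} in general: Calabi--Yau factors of small Picard number are not covered. The threshold in (iv) is very large and has not been optimised, and we know no example exceeding it in small dimension. It matters that it is explicit, since uniform upper bounds for Picard numbers, the subject of K.~Xu's preprint \cite{XuK26}, could make an unspecified threshold vacuous. Remark \ref{rmk:ex} gives examples in every dimension $n\ge23$. Finally, the proofs rely on the recent preprints quoted in Theorems \ref{thm:gmm} and \ref{thm:fin}. The first of these is also what allows us to drop the termination hypothesis.

\subsection*{Organization}
Section \ref{sec:prel} collects the results we quote. Section \ref{sec:short} names the property in Theorem \ref{thmC} and checks it for the factors (i)--(iii), for products and for finite images. Sections \ref{sec:thin} and \ref{sec:thick} prove Theorem \ref{thmC}. Section \ref{sec:cone} deduces the cone conjecture for the generic fibre, and Section \ref{sec:proof} proves Theorem \ref{thmA} and Corollary \ref{corB}.

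\subsection*{Conventions}
Varieties are complex unless stated otherwise. A \emph{$K$-trivial fibration} is a projective surjective morphism $X\to S$ with connected fibres between normal quasi-projective varieties, together with a boundary $\Delta$ such that $K_X+\Delta\equiv_S0$. An \emph{irreducible Calabi--Yau variety} is a projective variety $Z$ of dimension $n\geq3$ with canonical singularities and $K_Z\sim0$, no quasi-\'etale cover of which has a nonzero reflexive $i$-form with $0<i<n$.

\section{Preliminaries}\label{sec:prel}

\subsection{Convex geometry}
Let $\Lambda$ be a lattice, $C\subset\Lambda_\R$ an open convex cone containing no line, and $\Gamma\subset\GL(\Lambda)$ a group preserving $C$. The pair $(C,\Gamma)$ is \emph{of polyhedral type} if $C^+=\Gamma\cdot\Pi$ for a rational polyhedral cone $\Pi$.

\begin{thm}[Looijenga {\cite[Sections 4 and 5]{Loo14}}]\label{thm:loo}
Suppose that for every $\Gamma$-invariant lattice $\Lambda'\subset\Lambda_\Q$, the extreme points of $\Conv(C\cap\Lambda')$ form finitely many orbits. Then $(C,\Gamma)$ is of polyhedral type. If $(C,\Gamma)$ is of polyhedral type, then:
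\begin{enumerate}
\item $C^+$ has a rational polyhedral fundamental domain, and $\Gamma$ is finitely generated;
\item every face of $C^+$ is of polyhedral type under its stabiliser;
\item every face of $C^+$ is cut out by a rational linear form which is non-negative on $C$.
\end{enumerate}
\end{thm}

\begin{lem}\label{lem:faces}
Let $(C,\Gamma)$ be of polyhedral type. Let $\cD\subset C^+$ be a $\Gamma$-invariant convex cone containing $0$ and a nonzero point of every nonzero face of $C^+$. Then $\cD=C^+$.
\end{lem}

\begin{proof}
By induction on the dimension and Theorem \ref{thm:loo}(2), we may assume that $\cD$ contains all proper faces. Choose nonzero $g_1,\dots,g_r\in\Lambda$ generating a cone whose translates cover $C^+$. Each $g_i$ lies in $\cD$ or in $C$.

Suppose first that there is a point $e\in\cD\cap C$. Put $g_i'=g_i$ if $g_i\in\cD$, and let $g_i'$ be a small positive multiple of $e$ otherwise. For some $\delta>0$, all the vectors $g_i-g_i'$ and $g_i'-\delta g_i$ lie in $C^+$. So every $x\in C^+$ can be written as $x'+x_1$ with $x'\in\cD$, $x_1\in C^+$ and $(1-\delta)x-x_1\in C^+$. Repeating this with $x_1$, we get remainders tending to $0$. Hence $\cD$ is dense in $C^+$. Being convex, it contains $C$.

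Suppose now that $\cD\cap C=\emptyset$. Then $\cD$ is the union of the proper faces. It spans a nonzero rational $\Gamma$-invariant subspace $V'$, which misses $C$ because $\cD$ lies in a supporting hyperplane. Fix $0\neq e\in\cD\cap\Lambda$ and $x\in C\cap\Lambda$. For $j\geq1$, subtract nonzero elements of $\cD\cap\Lambda$ from $jx$ for as long as the result stays in $C$. The process ends at a point $x_j=\gamma_j\sum_i a_{ij}g_i$ with $\gamma_j\in\Gamma$ and $a_{ij}\geq0$. The $a_{ij}$ are bounded, for otherwise we could still subtract $\gamma_jg_i$ (if $g_i\in\cD$) or $\gamma_je$ (if $g_i\in C$). Thus the $x_j$ lie in finitely many orbits. But the image of $x_j$ in $\Lambda/(\Lambda\cap V')$ is nonzero and divisible by $j$, and $\Gamma$ preserves divisibility. This is a contradiction.
\end{proof}

\subsection{Birational geometry}
Let $V$ be a $\Q$-factorial normal projective variety. We write $\Lambda(V)\subset N^1(V)_\R$ for the lattice of classes of integral Weil divisors, and $D\le D'$ if $D'-D$ is pseudoeffective. The divisorial Zariski decomposition \cite{Nak04} is written $D=P(D)+N(D)$.

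\begin{thm}[OpenAI; see {\cite[Theorem 1.1]{HJL26}}]\label{thm:gmm}
A projective log canonical pair $(V,B)$, with $B$ an $\R$-boundary and $K_V+B$ pseudoeffective, has a good minimal model.
\end{thm}

\begin{thm}\label{thm:fin}
Consider projective klt pairs $(V,B)$ of fixed dimension with $K_V+B\equiv0$ and with coefficients in a fixed finite subset of $\Q$.
\begin{enumerate}
\item \cite[Corollary 1.6]{Bir23} Those which carry a nef and big integral Weil divisor of volume at most $v$ are log bounded.
\item \cite{Ser26} A log bounded set of pairwise crepant birational such pairs contains finitely many isomorphism classes.
\item \cite{Ser26} For each such pair, $\Aut(V,B)$ has finitely many orbits on the ample Cartier classes of given volume.
\end{enumerate}
\end{thm}

Now let $X$ be a $\Q$-factorial terminal irreducible Calabi--Yau variety of dimension $n$, with smooth locus $U$, and put $\Omega=\Omega^1_U$. Every small $\Q$-factorial modification $X'$ of $X$ is a variety of the same kind, and we identify $N^1(X')$ with $N^1(X)$. The cotangent sheaf is stable of slope zero for every polarisation \cite[Proposition 8.20]{GKP16}. By \cite{BCHM10}, the positive part of a big $\Q$-divisor is a $\Q$-divisor which is nef on some $X'$.

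A \emph{test curve} is a general complete intersection of $n-1$ members of a very ample linear system on some $X'$. It is a smooth complete curve in $U$, and it moves in a dominant family of such curves. So it has non-negative degree on effective divisors.

\begin{lem}\label{lem:test}
A $\Q$-divisor $B$ on $X$ which is not pseudoeffective has negative degree on some test curve.
\end{lem}

\begin{proof}
Let $A$ be ample. The function $t\mapsto\vol(A+tB)$ vanishes for $t\gg0$. By \cite[Theorem A]{BFJ09} it has negative derivative at some rational $t$ for which $A+tB$ is big. This derivative is $nP^{n-1}\cdot B$, computed on a modification $X'$ where $P=P(A+tB)$ is nef. Now perturb $P$ to an ample class on $X'$.
\end{proof}

\subsection{Successive minima}
Let $L$ be an ample $\Q$-divisor on $X$ and $x$ a very general point. Let $B_t(x)$ be the intersection of the supports of all effective $D\sim_\Q L$ with $\mult_xD\ge t$. Following \cite{AI20}, put
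\[\eps_i=\sup\{t: B_t(x)\text{ has codimension at least } i\text{ at }x\},\qquad 1\le i\le n.\]
These numbers do not depend on $x$, and $\eps_1\ge\dots\ge\eps_n>0$. The first is the supremum of the multiplicities $\mult_xD$, and the last is the Seshadri constant. By \cite{AI20},
\begin{equation}\label{eq:AI}
\eps_1\cdots\eps_n\le L^n\le\eps_1^n.
\end{equation}

\begin{lem}[{\cite[Proposition 2.3]{EKL95}, \cite[Lemma 5.3]{HJL26}}]\label{lem:diff}
Let $t$ be rational with $\eps_n<t<\eps_1$. Let $V$ be of maximal dimension among the components of $B_t(x)$ through $x$. Then $(V,x)$ is a very general member of a covering family, and $\mult_VD\ge\mult_xD-t$ for every effective $D\sim_\Q L$.
\end{lem}

Let $mL$ be Cartier. Filter $H^0(X,mL)\otimes\cO_U$ by the kernels of the jet maps. The $j$-th graded piece has the form $\cL_{m,j}\otimes\cO(mL)$ with $\cL_{m,j}\subset\Sym^j\Omega$. The fibre of $\cL_{m,j}$ at $x$ consists of the leading forms of the sections vanishing to order $j$ at $x$. We have
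\begin{equation}\label{eq:wronski}
\sum_j\rk\cL_{m,j}=h^0(mL),\qquad \sum_jc_1(\cL_{m,j})=-h^0(mL)\,mL.
\end{equation}
In the situation of Lemma \ref{lem:diff}, blowing up $x$ shows that such a form $g$ has multiplicity at least $j-tm$ along the projectivised tangent cone of $V$. Equivalently,
\begin{equation}\label{eq:direction}
\partial_u^{\,e}g=0\quad\text{for all } e>tm\text{ and all $u$ in the tangent cone of $V$ at $x$.}
\end{equation}

\section{Varieties with short divisors}\label{sec:short}

\begin{defn}
A $\Q$-factorial normal projective variety $V$ of dimension $n$ \emph{has short divisors} if there is $c>0$ with the following property. For every big $\Q$-divisor $D$ there is a nonzero class $\Theta\in\Lambda(V)\cap\Eff(V)$ with $c\vol(D)^{1/n}\,\Theta\le D$.
\end{defn}

\begin{lem}\label{lem:old}
The varieties in (i), (ii) and (iii) of Theorem \ref{thmA} have short divisors.
\end{lem}

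\begin{proof}
On an abelian variety, the translates of a cone spanned by finitely many nonzero effective integral classes $g_i$ cover the ample cone \cite{PS12}. If $D=\sum a_ig_i$, then $\vol(D)\le(\max a_i)^n\vol(\sum g_i)$, which gives the claim.

In the other two cases, let $q$ be the intersection form or the Beauville--Bogomolov--Fujiki form, scaled to be integral on $\Lambda(V)$. We use the standard properties of Zariski decompositions; see \cite{KMPP19,LMP24} for the symplectic case. The open positive cone of $q$ consists of big classes. For $D$ big, $\vol(D)$ is a fixed multiple of $q(P(D))^{n/2}$. The positive part of a rational pseudoeffective class lies in $\Mov^+(V)$. Since $\Mov^+(V)\subset\Eff(V)$, by hypothesis or by \cite[Lemma 6.4]{Fau26}, every rational pseudoeffective class is effective.

Put $P=P(D)/q(P(D))^{1/2}$. It suffices to find a nonzero pseudoeffective $\Theta\in\Lambda(V)$ bounded by a fixed multiple of $P$. Consider the Euclidean norm $\|y\|^2=2q(y,P)^2-q(y)$. The covolume of $\Lambda(V)$ for this norm does not depend on $P$. We have $|q(y)|\le\|y\|^2$, and $\sqrt2\|y\|P\pm y$ lies in the closed positive cone.

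If some nonzero $y\in\Lambda(V)$ has $\|y\|<1$, then $q(y)=0$ and one of $\pm y$ will do. Otherwise Minkowski's second theorem bounds the covering radius of $\Lambda(V)$ by a constant $r$. A lattice point $\Theta$ at distance at most $r$ from $2rP$ is then big and satisfies $\Theta\le4rP$.
\end{proof}

\begin{lem}\label{lem:stable}
Let $V_1$ and $V_2$ have short divisors.
\begin{enumerate}
\item If $h^1(\cO_{V_2})=0$, then $V_1\times V_2$ has short divisors.
\item If $\gamma\colon V_1\to V$ is finite and surjective with $V$ normal, then $V$ has short divisors.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The product is $\Q$-factorial and $N^1(V_1\times V_2)=N^1(V_1)\oplus N^1(V_2)$; see \cite[Section 5]{Fau26}. Let $n_i=\dim V_i$ and $n=n_1+n_2$. A big class $D_1+D_2$ has big components and volume $\binom n{n_1}\vol(D_1)\vol(D_2)$. Hence $\vol(D_i)^{1/n_i}\geq\frac12\vol(D_1+D_2)^{1/n}$ for some $i$. Pull back the class provided by $V_i$.

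(2) Taking norms shows that $V$ is $\Q$-factorial. We have $\vol(\gamma^*D)\ge\vol(D)$. If $t\Theta\le\gamma^*D$, then $t\gamma_*\Theta\le\deg(\gamma)D$, and $\gamma_*\Theta$ is nonzero, integral and effective.
\end{proof}

\section{Unbalanced polarisations and fibrations}\label{sec:thin}

In this section and the next, $X$ is a $\Q$-factorial terminal irreducible Calabi--Yau variety of dimension $n$, $L$ is an ample $\Q$-divisor on $X$, and
\[R=n^{n^2}.\]

\begin{prop}\label{prop:thin}
If $\eps_1\ge R\eps_n$, there is a nonzero $\Theta\in\Lambda(X)\cap\Eff(X)$ with $\frac{\eps_1}{3(n+1)!\,R}\,\Theta\le L$.
\end{prop}

\begin{proof}
Since $(2(n+1)!)^{n-1}\le R$, there is an index $r$ with $\eps_r\ge2(n+1)!\,\eps_{r+1}$. Take the smallest one, so that $\eps_r\ge\eps_1/R$. Fix a rational number $t$ with
\[\eps_{r+1}<t\le\frac{2\eps_r}{3(n+1)!}.\]

\emph{Step 1. We construct a rational fibration.}
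Both $B_t(x)$ and $B_{2t}(x)$ have dimension $n-r$ at $x$. Let $V$ be a component of $B_t(x)$ through $x$ of that dimension. It is also a component of $B_{2t}(x)$. Let $y\in V$ be very general, hence very general in $X$, and let $V'$ be an $(n-r)$-dimensional component of $B_t(y)$ through $y$. By Lemma \ref{lem:diff}, an effective $D\sim_\Q L$ with $\mult_xD\ge2t$ has $\mult_yD\ge t$, so it contains $V'$. Thus $V'\subset B_{2t}(x)$. As $y$ lies on no other component of $B_{2t}(x)$, we get $V'=V$.

So $V$ is determined by $x$ and is constant along itself. The subvarieties $V$ are therefore the general fibres of a dominant rational map $X\dashrightarrow Y$. Let $\cF\subset T_U$ be the induced foliation and $\cN\subset\Omega$ its conormal sheaf, which is saturated of rank $r$. Put $\Theta=K_\cF=-c_1(\cN)$. By stability, $\Theta\not\equiv0$.

\emph{Step 2. The class $\Theta$ is effective.}
Weak semistable reduction \cite{AK00} gives an alteration $Y_1\to Y$ with $Y_1$ smooth, and a normal model $X_1\to Y_1$ of the base change which is flat with reduced fibres. We may assume that $X_1$ maps to $X$ by a generically finite morphism $g$. The induced foliation $\cF_1$ has canonical class $K_{X_1/Y_1}$.

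A smooth model of the general fibre has effective canonical class, because $X$ is terminal with $K_X\sim0$. So it has a good minimal model by Theorem \ref{thm:gmm}. Kawamata's theorem \cite[Theorem 1.1(ii)]{Kaw85} says that then the relative canonical class of a smooth model has non-negative Iitaka dimension. Hence $K_{X_1/Y_1}$ is $\Q$-linearly equivalent to an effective divisor.

Let $P\subset X$ be a prime divisor. If $P$ dominates $Y$, then $g$ is \'etale over its generic point. If not, $P$ is $\cF$-invariant, so vector fields of $\cF$ lift through the ramification over $P$ and stay independent. In both cases $g^*\cF=\cF_1$ over the generic point of $P$. Therefore $g_*K_{X_1/Y_1}\sim\deg(g)\,\Theta$, and $\Theta$ is effective.

\emph{Step 3. We attach a convex body to a test curve.}
Fix a modification $X'$ and an ample divisor $A$ on it, and compute all degrees against $A^{n-1}$. Put $\kappa=\deg\Theta$. The Harder--Narasimhan filtrations of $\cN$ and $\Omega/\cN$ give a filtration of $\Omega$ with semistable quotients $Q_1,\dots,Q_l$. Choose a basis $z_1,\dots,z_n$ of the generic fibre of $\Omega$ adapted to it, so that $z_1,\dots,z_r$ span $\cN$. Let $\mu_i$ be the slope of the quotient to which $z_i$ belongs. Since $\Omega$ is semistable of slope zero,
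\begin{equation}\label{eq:slopes}
\mu_1,\dots,\mu_r\le0,\quad \mu_{r+1},\dots,\mu_n\ge0,\quad \sum_{i\le r}\mu_i=-\kappa,\quad\sum_{i>r}\mu_i=\kappa.
\end{equation}
Order the monomials by their degree in the variables of $Q_l$, then by their degree in those of $Q_{l-1}$, and so on, breaking ties lexicographically. Let $\Sigma_m\subset\Z^n$ be the set of exponents of the largest monomials of the nonzero elements of the generic fibres of all the $\cL_{m,j}$.

The sheaf $\Sym^j\Omega$ is filtered, in codimension one, by the semistable sheaves $\bigotimes_e\Sym^{d_e}Q_e$. Intersecting this filtration with $\cL_{m,j}$ and using \eqref{eq:wronski}, we obtain
\[-|\Sigma_m|\,m\deg L=\sum_j\deg\cL_{m,j}\le\sum_{\alpha\in\Sigma_m}\sum_i\alpha_i\mu_i.\]
The set $\Sigma_m$ is also the set of values on $H^0(X,mL)$ of a valuation with group $\Z^n$ centred at a very general point $x$. So the sets $\frac1m\Sigma_m$ equidistribute in a convex body $\mathbf O\subset\R^n_{\geq0}$ of volume $L^n/n!$ \cite{Bou14}. If $\bar\alpha$ is its barycentre, then
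\begin{equation}\label{eq:bary}
0\le\deg L+\sum_i\bar\alpha_i\mu_i.
\end{equation}

\emph{Step 4. We estimate the barycentre.}
Let $M_i$ be the maximum of the $i$-th coordinate on $\mathbf O$. By convexity, $M_i/(n+1)\le\bar\alpha_i\le M_i$. Applying \eqref{eq:direction} to the vectors of $\cF_x$ gives $M_i\le t$ for $i>r$.

We claim that for each $e$, at least $n-e+1$ of the $M_i$ are at most $\eps_e$. This is clear if $\eps_e=\eps_1$. Otherwise take a rational $t'$ with $\eps_e<t'<\eps_1$. Lemma \ref{lem:diff} provides a subvariety through $x$ whose tangent cone $T$ has dimension at least $n-e+1$. For $0\ne u\in T$, let $i(u)$ be the index of the smallest variable $z_i$ with $z_i(u)\ne0$. Suppose that $g$ has largest monomial $z^\alpha$ and that $d\le\alpha_{i(u)}$. Then $z^\alpha/z_{i(u)}^d$ occurs in $\partial_u^{\,d}g$. So \eqref{eq:direction} gives $M_{i(u)}\le t'$. The forms $z_{i(u)}$ have no common zero on $T\setminus\{0\}$, so there are at least $n-e+1$ distinct indices $i(u)$. Letting $t'$ decrease to $\eps_e$ proves the claim.

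Thus the $e$-th largest of the $M_i$ is at most $\eps_e$. On the other hand $\prod\eps_e\le L^n\le n!\prod M_i$ by \eqref{eq:AI}. So the $e$-th largest is at least $\eps_e/n!$. In particular, $r$ of the $M_i$ are at least $\eps_r/n!>t$, and these must be $M_1,\dots,M_r$. We conclude that $\bar\alpha_i\ge\eps_r/(n+1)!$ for $i\le r$ and $\bar\alpha_i\le t$ for $i>r$. Now \eqref{eq:slopes} and \eqref{eq:bary} give
\[\deg L\ge\Big(\frac{\eps_r}{(n+1)!}-t\Big)\kappa\ge\frac{\eps_1}{3(n+1)!\,R}\deg\Theta.\]
Since $X'$ and $A$ were arbitrary, Lemma \ref{lem:test} finishes the proof.
\end{proof}

\section{Balanced polarisations and Frobenius}\label{sec:thick}

We fix the integers
\[a=n(3R)^n,\qquad b=7(a+1)(n+1)R,\qquad\beta=2nb+2,\qquad k=n2^{n+1}\beta.\]
For $n\ge3$ we have $k+n\le85n^3(n+1)6^nR^{n+1}$ and $510n^3(n+1)6^n\le R^2$. Hence
\begin{equation}\label{eq:threshold}
n\big(3R(k+n)\big)^n\le R^{n(n+4)}\le n^{3n^4}.
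\end{equation}

\begin{prop}\label{prop:thick}
If $\eps_1<R\eps_n$ and $\rho(X)>n^{3n^4}$, there is a nonzero effective Weil divisor $\Theta$ with $\frac{\eps_1}{kR}\,\Theta\le L$.
\end{prop}

Rescaling $L$, we assume from now on that $1<\eps_n\le\eps_1<R$. Then $1<L^n<R^n$, and it suffices to find $\Theta$ with $\Theta\le kL$.

Choose $d$ such that $H=dL$ is very ample and $\Omega$ is semistable on a general complete intersection curve $\Gamma_0$ of members of $|H|$ \cite{Fle84}. Let $K=\C(X)$, and fix a basis $z_1,\dots,z_n$ of the generic fibre of $\Omega$. We trivialise $H$ at the generic point and order monomials lexicographically.

\subsection{Symmetric differentials}

\begin{lem}\label{lem:count}
Let $\mathsf V\subset H^0(U,\Sym^j\Omega\otimes\cO(lH))$ be a subspace generating a subsheaf of rank $g$. Then $\dim\mathsf V\le g\,\big(l^nH^n/n!+O(l^{n-1})\big)$, with an error term independent of $j$ and $\mathsf V$.
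\end{lem}

\begin{proof}
Choose a flag $X\supset X_1\supset\dots\supset X_{n-1}=\Gamma_0$ of general hyperplane sections. Filter $\mathsf V$ by the order of vanishing along $X_1$, then filter the graded pieces along $X_2$, and so on. Passing to leading terms does not increase the rank of the generated subsheaf. We obtain spaces $\mathsf V_I$, indexed by $I\in\Z_{\geq0}^{n-1}$, of sections of $\Sym^j\Omega|_{\Gamma_0}\otimes\cO((l-|I|)H)$, each generating a subsheaf of rank at most $g$. Since $\Sym^j\Omega|_{\Gamma_0}$ is semistable of degree zero, $\mathsf V_I=0$ for $|I|>l$, and $\dim\mathsf V_I\le g((l-|I|)H^n+1)$ otherwise. Now sum over $I$.
\end{proof}

\begin{lem}\label{lem:monomials}
For $m$ large and divisible, and for each $i$, the $K$-span of $H^0(U,\Sym^m\Omega\otimes\cO(2(a+1)mL))$ contains a form $f_i$ with largest monomial $(z_1\cdots z_n\cdot z_i)^{m/(n+1)}$.
\end{lem}

\begin{proof}
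View $H^0(amL)\otimes H^0(mL)$ as a space of sections on $U\times U$, and filter it by the order of vanishing along the diagonal. The $j$-th graded piece is a subspace of $H^0(U,\Sym^j\Omega\otimes\cO((a+1)mL))$. Its $K$-span $G_j$ lies in the generic fibre of $\cL_{m,j}$. By Lemma \ref{lem:count},
\[\sum_j\dim_KG_j\ge(1-o(1))\Big(\frac a{a+1}\Big)^nh^0(mL).\]
So for $m\gg0$, \eqref{eq:wronski} gives
\[\sum_j(\rk\cL_{m,j}-\dim_KG_j)<\frac na\cdot\frac{R^nm^n}{n!}=\frac{m^n}{3^nn!}\le\Big(\frac m{n+1}\Big)^n.\]
Since $\eps_n>1$, the sheaf $\cL_{m,j}$ has full rank in $\Sym^j\Omega$ for $j\le m$. Hence fewer than $(m/(n+1))^n$ monomials of degree at most $m$ fail to be the largest monomial of an element of some $G_j$.

The monomial in the statement has degree $m$ and more than $2(m/(n+1))^n$ divisors. So it is a product of two monomials which do not fail. Multiply the corresponding forms.
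\end{proof}

\subsection{Proof of Proposition \ref{prop:thick}}
Only finitely many classes of nonzero effective Weil divisors $\Theta$ satisfy $\Theta\cdot\Gamma_0\le kL\cdot\Gamma_0$. Suppose that none of them satisfies $\Theta\le kL$. By Lemma \ref{lem:test}, there is then a finite set $\mathcal T$ of test curves, containing $\Gamma_0$, such that
\begin{equation}\label{eq:absurd}
\text{no nonzero effective Weil divisor $\Theta$ has }\Theta\cdot\Gamma\le kL\cdot\Gamma\text{ for all }\Gamma\in\mathcal T.
\end{equation}
We construct such a divisor in large characteristic and then lift it.

\medskip
\emph{Step 1. Reduction modulo $p$.}
Put $\rho=\rho(X)$. Choose Cartier divisors forming a basis of $N^1(X)_\Q$. By Lemma \ref{lem:test}, we can choose $\rho$ test curves whose intersection matrix with these divisors is invertible. Fix a very general point $x\in U$, with exceptional divisor $E_x$ on the blow-up. The class $L-RE_x$ is not pseudoeffective. By \cite{BDPP13}, it has negative degree against a product of ample classes on some higher model.

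Spread all these data out over a finitely generated $\Z$-algebra, including the families of the test curves and the sections used in Lemma \ref{lem:monomials}. After inverting an element, consider a geometric fibre over a closed point of characteristic $p\gg0$. We keep the same notation for it, and call its ground field $\mathbb F$. Put $D=\lfloor p/(3dR)\rfloor H$. The following properties hold.
\begin{enumerate}[(a)]
\item $X$ is Cohen--Macaulay, $U$ is smooth with complement of codimension at least $3$, and $\omega_U\cong\cO_U$. In particular $H^1(U,jD)=H^1(X,jD)=0$ for $j\ge1$.
\item The numbers $N_j=h^0(jD)$ satisfy $N_1\ge p^n/(n!(3R)^n)$ and $nN_2+N_1\le n2^{n+1}N_1$.
\item A nonzero section of $jD$ vanishes at $x$ to order less than $jp/3$.
\item The first Chern classes of the chosen divisors span a subspace $\mathsf H\subset H^1(U,\Omega)$ of dimension $\rho$.
\item The curves of $\mathcal T$ have non-negative degree on effective divisors of $U$.
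\end{enumerate}
For (d), restrict the classes to the $\rho$ chosen curves. Let
\[0\to\Omega\to\cE\to\mathsf H\otimes\cO_U\to0\]
be the universal extension, and let $\phi$ be the absolute Frobenius of $U$.

\medskip
\emph{Step 2. There is a generically bijective map $\cO(-bD)^{n}\to\phi^*\Omega$.}
Multiply $f_i^{\lfloor(p-1)(n+1)/m\rfloor}$ by a monomial of bounded degree, so as to obtain a form $f_i'$ with largest monomial $(z_1\cdots z_n)^{p-1}z_i^p$. This form lies in the span, over the function field, of the sections of $\Sym^{n(p-1)+p}\Omega\otimes\cO(bD)$. Indeed, the required twist is at most $(2(a+1)(n+1)p+O(1))L$, and this is less than $bD$ for $p\gg0$.

The Cartier operator on the fibres of the tangent bundle defines a map of vector bundles
\[\tau\colon\Sym^{n(p-1)+p}\Omega\to\phi^*\Omega\otimes\omega_U^{p-1}\cong\phi^*\Omega.\]
Up to a common nonzero factor, it sends $(z_1\cdots z_n)^{p-1}z_i^p$ to $\phi^*z_i$, and it kills all other monomials. The matrix of the $\tau(f_i')$ is therefore triangular with nonzero diagonal. So $\phi^*\Omega\otimes\cO(bD)$ is generically generated by global sections, as required.

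Taking the adjugate and multiplying by a section of $bD$, we get an injection $\phi^*\Omega\to\cO(nbD)^n$. By (a), it extends to a map $\psi\colon\phi^*\cE\to\cO(nbD)^n$. Put
\[W_j=H^0(U,\phi_*\cO(jD)),\qquad\cV_j=\phi_*\cO((nb+j)D)^n.\]
Here $\mathbb F$ acts on $W_j$ through $p$-th powers, $\dim W_j=N_j$, and $\cV_j$ is locally free of rank $np^n$. Define
\[\theta_j\colon\cE\otimes W_j\to\cV_j,\qquad e\otimes w\mapsto w\,\psi(\phi^*e).\]
These maps are $\cO_U$-linear and commute with multiplication by elements of $W_1$.

For $j\le3$, property (c) shows that $W_j$ injects into the fibre $\cO(jD)/\mathfrak m_x^{[p]}\cO(jD)$ of $\phi_*\cO(jD)$ at $x$. Hence $W_j\otimes\cO_U\to\phi_*\cO(jD)$ is injective, and so
\begin{equation}\label{eq:inj}
\theta_j\text{ is injective on }\Omega\otimes W_j\text{ for }j\le3.
\end{equation}

\medskip
\emph{Step 3. We bound the subsheaves of $\cV_2$.}
Let $M$ be a line bundle on $U$, and let $\sigma\colon M\to\bigwedge^r\cV_2$ be a nonzero map with $r\geq1$, vanishing to order $\nu$ at $x$. We claim that
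\begin{equation}\label{eq:bound}
M\cdot\Gamma\le\frac{r\beta}{3R}\,L\cdot\Gamma\ \text{ for all }\Gamma\in\mathcal T,\qquad\text{and}\qquad\nu<\frac{r\beta}3\ \text{ if $M$ is trivial.}
\end{equation}

For a divisor $B$, the bundle $\phi^*\phi_*\cO(B)$ is filtered by subbundles with quotients $T^l\Omega\otimes\cO(B)$, where $0\le l\le n(p-1)$ and $T^l$ is the truncated symmetric power \cite{Sun08}. Multiplication gives a perfect pairing between $T^l\Omega$ and $T^{n(p-1)-l}\Omega$ with values in $\omega_U^{p-1}\cong\cO_U$. So $T^l\Omega$ embeds in $(\Sym^{n(p-1)-l}\Omega)^\vee$. By Step 2, $\phi^*T^l\Omega$ then injects into a direct sum of copies of $\cO(npbD)$.

Consequently $(\phi^2)^*\bigwedge^r\cV_2$ is filtered by subbundles whose quotients inject into direct sums of copies of $\cO(rp\beta D)$. The first nonzero component of $(\phi^2)^*\sigma$ gives a nonzero section of $\cO(rp\beta D)\otimes M^{-p^2}$ which vanishes to order at least $p^2\nu$ at $x$. Now \eqref{eq:bound} follows from (e) and (c).

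\medskip
\emph{Step 4. We find a large kernel.}
Split $\cE$ near $x$. This gives a linear map $\mathsf H\otimes W_1\to\cV_1/\mathfrak m_x^k\cV_1$ induced by $\theta_1$. By (b) and \eqref{eq:threshold},
\[\rho N_1>np^n\frac{(k+n)^n}{n!}\ge np^n\binom{k+n-1}n=\dim\cV_1/\mathfrak m_x^k\cV_1.\]
This is the only place where the size of $\rho$ is used. Hence there are a nonzero $\xi\in\mathsf H\otimes W_1$ and a lift $\tilde\xi\in(\cE\otimes W_1)_x$ of $\xi$ with $\theta_1(\tilde\xi)\in\mathfrak m_x^k\cV_1$.

Let $\cA\subset\cE\otimes W_2$ be the preimage of $\xi W_1\otimes\cO_U\subset\mathsf H\otimes W_2\otimes\cO_U$. It fits into an exact sequence
\[0\to\Omega\otimes W_2\to\cA\to W_1\otimes\cO_U\to0,\]
so $\det\cA$ is trivial. Let $\cR$ be the kernel of $\theta_2|_\cA$, and let $s$ be its rank. By \eqref{eq:inj}, $\cR$ injects into $W_1\otimes\cO_U$. We write this injection as $e\mapsto u_e$. The image of $\theta_2|_\cA$ has rank $r=nN_2+N_1-s$, and $r\beta\le kN_1$ by (b).

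Choose a subspace $W'\subset W_1$ which is complementary to $\cR$ at the generic point, and let $\cA'\subset\cA$ be the preimage of $W'\otimes\cO_U$. Then $\cA'$ has rank $r$ and trivial determinant, and $\theta_2$ is injective on it. Near $x$, it has a basis consisting of a basis of $\Omega\otimes W_2$ and the elements $u\tilde\xi$, for $u$ in a basis of $W'$. We have $\theta_2(u\tilde\xi)=u\,\theta_1(\tilde\xi)\in\mathfrak m_x^k\cV_2$. So $\bigwedge^r(\theta_2|_{\cA'})$ vanishes to order at least $k(N_1-s)$ at $x$.

The second part of \eqref{eq:bound} gives $k(N_1-s)<kN_1/3$, that is, $s>2N_1/3$. The first part, applied to $\det(\cA/\cR)=(\det\cR)^{-1}$, then gives
\begin{equation}\label{eq:degR}
-c_1(\cR)\cdot\Gamma\le\frac{kN_1}{3R}\,L\cdot\Gamma\le s\,kL\cdot\Gamma\qquad\text{for all }\Gamma\in\mathcal T.
\end{equation}

\medskip
\emph{Step 5. We extract a divisor.}
Let $e$ and $e'$ be local sections of $\cR$. The section $u_{e'}e-u_ee'$ of $\cE\otimes W_3$ maps to zero in $\mathsf H\otimes W_3\otimes\cO_U$, and it is killed by $\theta_3$. By \eqref{eq:inj},
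\begin{equation}\label{eq:rankone}
u_{e'}\,e=u_e\,e'.
\end{equation}

Let $y\in U$ be a closed point, and trivialise $D$ at $y$. Taking $p$-th roots of values at $y$ defines an $\mathbb F$-algebra homomorphism $\bigoplus W_j\to\mathbb F$, which we denote by $w\mapsto w(y)$. For general $y$ we have $\xi(y)\ne0$ in $\mathsf H$, and the elements $u_e(y)$ form a nonzero ideal sheaf $\mathcal I_y\subset\cO_U$.

By \eqref{eq:rankone}, the elements $e(y)$ form a subsheaf of $\cE$ of rank one. It maps isomorphically onto $\mathcal I_y\,\xi(y)\subset\mathsf H\otimes\cO_U$. So the extension with class $\xi(y)$ splits outside the zero locus of $\mathcal I_y$. If this locus had codimension at least two, the splitting would extend to $U$, contrary to (d). Hence the zero scheme of $\mathcal I_y$ has a nonzero divisorial part $\Theta_y$.

The ideals $\mathcal I_y$ form an algebraic family. So, for $y$ in a dense open set, the finitely many numbers $\Theta_y\cdot\Gamma$ do not depend on $y$. Evaluations at points of this open set span the dual of $W_1$. We can therefore choose $y_1,\dots,y_s$ in it such that
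\[\cR\to\bigoplus_{i=1}^s\cO_U(-\Theta_{y_i}),\qquad e\mapsto(u_e(y_i))_i\]
is injective. Taking determinants and using (e) and \eqref{eq:degR}, we get $\Theta_y\cdot\Gamma\le kL\cdot\Gamma$ for all $\Gamma\in\mathcal T$.

\medskip
\emph{Step 6. We return to characteristic zero.}
Since $\Gamma_0\in\mathcal T$, the divisors just constructed have $H$-degree bounded independently of the closed point. Effective Weil divisors of bounded degree in the fibres are parametrised by a scheme of finite type over our $\Z$-algebra. Stratify it so that the degrees on the curves of $\mathcal T$ are constant on each stratum. Our divisors occur over a dense set of closed points, so one of the strata containing them dominates the base. It provides a nonzero effective Weil divisor on the complex variety $X$ with the same degrees. This contradicts \eqref{eq:absurd}. \qed

\begin{proof}[Proof of Theorem \ref{thmC}]
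Replacing $Z$ by a small $\Q$-factorial modification, we may assume that $P=P(D)$ is nef. Choose an ample $\Q$-divisor $A\le P$ and put $L=(P+A)/2$. Then $L$ is ample and $L\le D$. By \eqref{eq:AI},
\[\eps_1\ge(L^n)^{1/n}\ge\tfrac12\vol(D)^{1/n}.\]
As $k\ge3(n+1)!$, Propositions \ref{prop:thin} and \ref{prop:thick} give the result with $c_n=1/(2kR)$.
\end{proof}

\section{From short divisors to the cone conjecture for the generic fibre}\label{sec:cone}

\begin{thm}\label{thm:generic}
Let $(X,\Delta)\to S$ be a $\Q$-factorial terminal $K$-trivial fibration. Suppose that the very general fibre is $\Q$-factorial, has short divisors, and has a rational boundary. Then there is a rational polyhedral cone $\Pi$ with
\[\Eff(X_\eta)=\Eff(X_\eta)^+=\PsAut(X_\eta,\Delta_\eta)\cdot\Pi.\]
\end{thm}

\begin{proof}
Let $K=\C(S)$. As in \cite[Section 6]{Fau26}, we identify the geometric generic fibre with a very general fibre $(V,B)$, by means of an isomorphism $\overline K\cong\C$. Let $\Gamma=\PsAut(V,B)$, let $\Lambda=\Lambda(V)$, and let $C$ be the big cone of $V$.

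\medskip
\emph{Step 1. For fixed $v$ and $e$, the big classes $D\in\Lambda$ with $\vol(D)\le v$ and with all coefficients of $N(D)$ at most $e$ form finitely many $\Gamma$-orbits.}

Let $\pi\colon V\dashrightarrow V_D$ be the ample model of $D$, which exists by \cite{BCHM10}. The pair $(V_D,\pi_*B)$ is klt and crepant birational to $(V,B)$. The integral Weil divisor $\pi_*D$ is ample of volume at most $v$. We have $P(D)=\pi^*\pi_*D$, and $N(D)$ is supported on the divisors contracted by $\pi$.

By Theorem \ref{thm:fin}(1) and (2), the pairs $(V_D,\pi_*B)$ fall into finitely many isomorphism classes. On each of them, a fixed multiple of every $\Q$-Cartier Weil divisor is numerically Cartier. So by Theorem \ref{thm:fin}(3), the triples $(V_D,\pi_*B,[\pi_*D])$ also fall into finitely many isomorphism classes.

An isomorphism between two such triples induces a crepant birational self-map of $(V,B)$. It lies in $\Gamma$ because $(V,B)$ is terminal. So modulo $\Gamma$ there are finitely many possibilities for $P(D)$ and for the set of contracted divisors. For each of them, $D$ lies in a bounded subset of $\Lambda$.

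\medskip
\emph{Step 2. Let $G\subset\GL(\Lambda)$ be a finite group preserving $C$, and let $\Lambda'$ be a lattice in $\Lambda_\Q^G$. Then the extreme points of $\Conv(C\cap\Lambda')$ lie in finitely many $\Gamma$-orbits.}

Choose an integer $e\geq1$ with $e\Lambda^G\subset\Lambda'\subset e^{-1}\Lambda$, and let $D$ be an extreme point. Suppose that $t\Theta\le D$ for some nonzero pseudoeffective $\Theta\in\Lambda$ and some $t>e|G|$. Put $\Theta'=e\sum_{g\in G}g\Theta\in\Lambda'$. Averaging over $G$ shows that $D\pm\Theta'$ are big, which contradicts extremality.

Hence the coefficients of $N(D)$ are at most $e|G|$. Since $V$ has short divisors, $\vol(D)$ is bounded too. Now apply Step 1 to $eD$.

\medskip
Taking $G$ trivial, Theorem \ref{thm:loo} shows that $(C,\Gamma)$ is of polyhedral type, and that the image of $\Gamma$ in $\GL(\Lambda)$ is finitely generated.

\medskip
\emph{Step 3. We have $\Eff(V)=C^+$.}

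By Lemma \ref{lem:faces}, it suffices to find a nonzero effective class in each nonzero face $F$ of $C^+$. Take $0\ne\xi\in F\cap\Lambda$. By Theorem \ref{thm:loo}(3), $F$ is cut out by an integral linear form $\ell$ which is non-negative on $C$.

If $\xi$ is not effective, then it has positive numerical dimension \cite[Chapter V, Section 1]{Nak04}. So $\vol(A+m\xi)\to\infty$ for a sufficiently ample divisor $A$. We get nonzero classes $\Theta_m\in\Lambda\cap\Eff(V)$ and numbers $t_m\to\infty$ with $t_m\Theta_m\le A+m\xi$. Then $0\le t_m\ell(\Theta_m)\le\ell(A)$. As $\ell(\Theta_m)$ is an integer, it vanishes for $m\gg0$. Thus $\Theta_m\in F$.

\medskip
\emph{Step 4. We descend to $K$.}

For an extension $K'/K$, let $\Gamma(K')$ be the group of elements of $\Gamma$ defined over $K'$. Choose a finite Galois extension $K'/K$, with group $G$, such that $\Gal(\overline K/K')$ acts trivially on $\Lambda$ and $\Gamma(K')$ has the same image as $\Gamma$ in $\GL(\Lambda)$. Then $N^1(X_\eta)_\R=\Lambda_\R^G$. The effective cone of $X_\eta$ is the intersection of $\Eff(V)$ with this subspace \cite[Lemma 6.1]{Fau26}, and the same holds for the big cone. By Step 3, $\Eff(X_\eta)=\Eff(X_\eta)^+$.

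By Step 2 and Theorem \ref{thm:loo}, it remains to prove the following. If $D$ is a $G$-invariant big class, then the $G$-invariant points of $\Gamma\cdot D$ form finitely many $\Gamma(K)$-orbits.

Let $\Gamma_D\subset\Gamma(K')$ be the stabiliser of $D$. An invariant point $\gamma D$, with $\gamma\in\Gamma(K')$, defines the cocycle $\sigma\mapsto\gamma^{-1}\sigma(\gamma)$ with values in $\Gamma_D$. Points with cohomologous cocycles lie in the same $\Gamma(K)$-orbit. So it suffices to show that $H^1(G,\Gamma_D)$ is finite.

The image of $\Gamma_D$ in $\GL(\Lambda)$ is finite, because it fixes an interior point of $C$. The kernel consists of automorphisms fixing an ample class. Hence $\Gamma_D$ contains $J(K')$ as a normal subgroup of finite index, where $J=\mathbf{Aut}^0(X_\eta,\Delta_\eta)$. The group $J$ is an abelian variety \cite[Theorem 4.5]{XuJ20}.

By the Lang--N\'eron theorem \cite{LN59}, $J(K')$ is an extension of a finitely generated group by a divisible group. So multiplication by $|G|$ on $J(K')$ has finite kernel and cokernel. It follows that $H^1(G,J(K'))$ is finite for every action of $G$ on this group. The fibres of the map from $H^1(G,\Gamma_D)$ to the finite set $H^1(G,\Gamma_D/J(K'))$ are quotients of such groups, for twisted actions. Thus $H^1(G,\Gamma_D)$ is finite.
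\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We pass from the generic fibre to the fibration with the following refinement of Li's work \cite{Li23}.

\begin{thm}[{\cite[Theorem C]{Fau26}}]\label{thm:faucher}
Let $(X,\Delta)\to S$ be a $\Q$-factorial terminal $K$-trivial fibration. Assume that the effective klt perturbations of the very general fibre have good minimal models. Assume also that $\Mov(X_\eta)\subset\PsAut(X_\eta,\Delta_\eta)\cdot\Pi$ for a rational polyhedral cone $\Pi\subset\Eff(X_\eta)$. Then the conclusions of Theorem \ref{thmA} hold.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thmA}]
The factors (i)--(iii) have short divisors by Lemma \ref{lem:old}, and the factors (iv) by Theorem \ref{thmC}. All factors other than $A$ have $h^1(\cO)=0$. By Lemma \ref{lem:stable}, the very general fibre is $\Q$-factorial and has short divisors. Theorem \ref{thm:generic} provides the cone $\Pi$ required in Theorem \ref{thm:faucher}, and Theorem \ref{thm:gmm} provides the good minimal models.
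\end{proof}

\begin{proof}[Proof of Corollary \ref{corB}]
Apply Theorems \ref{thmC} and \ref{thm:generic} with $S$ a point. By Theorem \ref{thm:loo}(1), the cone $\Eff(Z)=\Eff(Z)^+$ has a rational polyhedral fundamental domain. The statements on $\Mov^+(Z)$ and on the number of minimal models are Theorem \ref{thmA}.

Given Theorem \ref{thm:gmm}, the main theorem of \cite{GLSW24} turns a fundamental domain for $\Eff(Z)$ into a rational polyhedral fundamental domain for $\Aut(Z')$ on $\Nef(Z')\cap\Eff(Z')$, for every minimal model $Z'$. This cone equals $\Nef^+(Z')$, because rational pseudoeffective classes are effective.
\end{proof}

\begin{rmk}\label{rmk:ex}
Condition (iv) is satisfied in every dimension $n\ge23$. Let $s_0=2$ and $s_{i+1}=s_0\cdots s_i+1$ be Sylvester's sequence, and put $d=s_0\cdots s_n$, as in \cite{ETW22}. The Newton simplex of the forms of degree $d$ on $\mathbb P(d/s_0,\dots,d/s_n,1)$ is reflexive and has an edge of lattice length $s_n$. Take the toric variety defined by the fan over its faces. Batyrev's construction \cite{Bat94} gives a $\Q$-factorial terminal crepant model $Z$ of a general anticanonical hypersurface. The interior points of the edge give independent exceptional divisors, so
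\[\rho(Z)\ge s_n-1\ge2^{2^{n-1}},\]
which exceeds $n^{3n^4}$ for $n\ge23$. By the Lefschetz theorem, the quasi-\'etale covers of $Z$ are birational to non-degenerate toric hypersurfaces. These have no holomorphic forms of intermediate degree, so $Z$ is an irreducible Calabi--Yau variety.
\end{rmk}

\end{document}
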